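# Entire Curves in Varieties of General Type and the Kobayashi Conjectures for Almost Every Hypersurface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two results on entire curves, both in arbitrary dimension.

- On an $n$-dimensional projective manifold of general type, all Brody curves, and more generally all entire curves satisfying a mild growth condition, lie in a single set of Hausdorff dimension at most $2n-2$.
- Almost every hypersurface of degree $d\ge 2n-1$ in $\mathbb P^n$ ($n\ge3$) is Kobayashi hyperbolic. So is the complement of almost every hypersurface of degree $d\ge 2n+1$ ($n\ge2$).

The first is a metric form of the Green–Griffiths–Lang conjecture. The second is the full-measure form of Kobayashi's two conjectures, with no exceptional dimension. Jet differentials of high order place the curve in a leaf of an algebraic foliation, and a semialgebraic argument shows that few leaves can occur.

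## 1. Introduction

### 1.1. Motivation

An *entire curve* in a complex manifold is a nonconstant holomorphic map from $\mathbb C$. It is a *Brody curve* if its derivative is bounded. A compact manifold is Kobayashi hyperbolic exactly when it contains no Brody curve [Br]. The subject is guided by the following conjectures.

**Green–Griffiths–Lang Conjecture.** *The entire curves in a projective manifold of general type lie in one proper algebraic subset.*

**Kobayashi Conjectures.** *Let $X\subset\mathbb P^n$ be a generic hypersurface of degree $d$. Then $X$ is hyperbolic if $n\ge3$ and $d\ge2n-1$, and $\mathbb P^n\setminus X$ is hyperbolic if $n\ge2$ and $d\ge 2n+1$.*

In dimension two, Hou, Huynh, Merker and Xie [HHMX] reached the degrees $17$ and $12$. The degrees $15$ and $11$ followed in [CHLX, XZ]. In arbitrary dimension, hyperbolicity in large degree is due to Siu [Si] and Brotbek [Bro], and Bérczi–Kirwan [BK] gave a bound of order $n^4$.

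The work closest to this paper is that of Guo, Hou and Xie [GHX]. For very large $n$, they prove hyperbolicity of *almost every* hypersurface of degree $d\ge2n-2$, and of almost every complement when $d\ge2n+1$. They also report a companion paper covering many lower dimensions. It leaves compact cases open for $3\le n\le12$, as well as the complements of degree $2n+1$ for $3\le n\le6$. Their method varies the equation and does not address a fixed manifold.

For a fixed manifold of general type, McQuillan [Mc] proved the Green–Griffiths–Lang conjecture for surfaces with $c_1^2>c_2$. In all dimensions, Demailly [De] showed that entire curves satisfy an algebraic differential equation; see also Cadorel [Ca]. Such an equation does not by itself prevent the curves from covering the manifold.

### 1.2. The Two-Step Strategy

The proofs in [HHMX] have two steps. Two independent jet differentials make the curve tangent to a foliation on a surface, and McQuillan's theorem then rules out its leaf. The first step requires control of a base locus, and the second is special to surfaces.

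We keep this outline and replace both steps. The foliation may now have any rank and live on a variety of any dimension. Instead of ruling out each leaf, we bound the size of the set of leaves that can occur.

### 1.3. Main Results

The first key lemma supplies the foliation. The notation $B\ge c$ means that every nonzero quotient of $B$ has slope at least $c$ along the curve; see Section 2.3.

**Lemma 1.1 (Key Foliation Lemma).** *Let $k\subset\mathbb C$ be a countable algebraically closed field and $f$ an entire curve in a projective space. Let $X$ be a resolution of the smallest $k$-subvariety containing $f(\mathbb C)$, and assume that $X$ is not uniruled. Let $K$ be the differential field generated by $f^*k(X)$, and let $B\subset\Omega_X\otimes K$ be a subspace with $B\ge c$ for some $c>0$.*

*Then there are a $k$-variety $Y\to X$ with $k(Y)\subset K$ and an algebraic foliation $\mathcal F$ on $Y$, defined over $k$, such that the lift of $f$ is tangent to $\mathcal F$ and $B$ annihilates $\mathcal F$.*

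For the second lemma, a *foliated chart* $(Y^\circ,\mathcal F,\pi)$ consists of:

- a smooth closed irreducible subvariety $Y^\circ$ of a torus $(\mathbb C^*)^E$ with coordinates $z_1,\dots,z_E$, the first $\ell+q$ of which, written $(u_1,\dots,u_\ell,w_1,\dots,w_q)$, are étale coordinates on $Y^\circ$;
- a nonsingular algebraic foliation $\mathcal F$ of rank $\ell\ge1$, on which $du_1,\dots,du_\ell$ are everywhere independent;
- the projection $\pi:Y^\circ\to\mathbb C^s$ to $s$ of the coordinates.

Vectors at $z$ are measured by $|y|_z=\max_i|y_i/z_i|$, and covectors on $Y^\circ$ by the dual norm. For positive integers $L\le N$, an *$(L,N)$-disc* is a pair $(g,\xi)$ with the following properties.

**(D1)** We have $g=(g_1/g_0,\dots,g_E/g_0)$, where the $g_i$ are holomorphic on $|t|\le1+1/N$, with $|g_i|\le1$ and $|g_i(0)|\ge e^{-N}$. Away from the zeros of $g_0\cdots g_E$, the map $g$ takes values in $Y^\circ$ and is tangent to $\mathcal F$.

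**(D2)** Away from these zeros, $\xi(t)\in T^*_{g(t)}Y^\circ$ is holomorphic for $|t|<1$, continuous for $|t|\le1$, and annihilates $\mathcal F$. Its norm is at most $e^N$ everywhere and at most $e^{-L}$ on $|t|=1$. Finally $\xi(0)=\pi^*\xi_0$, where the largest coefficient of the covector $\xi_0$ has modulus $1$.

**Lemma 1.2 (Key Rigidity Lemma).** *Let $\mathcal R(Y^\circ,\mathcal F,\pi)$ be the set of $\zeta\in\mathbb C^s$ for which there are $(L_\nu,N_\nu)$-discs $(g^\nu,\xi^\nu)$ with*
$$L_\nu\to\infty,\qquad \log N_\nu=o(L_\nu),\qquad |\pi(g^\nu(0))-\zeta|\le e^{-L_\nu}.$$
*Then $\mathcal R(Y^\circ,\mathcal F,\pi)$ has Hausdorff dimension at most $2s-2$.*

Let $G_r(a,t)$ be the Green function of the disc $|t|<r$. For an entire curve $f$ in a projective space, put
$$T(r,a)=\int G_r(a,\cdot)\,f^*\omega_{\rm FS},\qquad T(r)=T(r,0),\qquad T^*(r)=\sup_{|a|<r}T(r,a).$$
Call $f$ *tame* if $\log T^*(r)=o(T(r))$ on a set of radii of infinite logarithmic measure. By Lemma 2.1, Brody curves are tame, and so are curves omitting a hypersurface. A curve that is not tame has derivative as large as $\exp\exp(cT(r))$ on arbitrarily large discs.

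**Theorem 1.3.** *Let $X$ be a projective manifold of general type of dimension $n$. The union of the images of all tame entire curves in $X$ has Hausdorff dimension at most $2n-2$. In particular, no Brody curve passes through almost every point of $X$.*

This is the dimension predicted by the Green–Griffiths–Lang conjecture. For $n\ge2$ it is attained after blowing up a point.

**Corollary 1.4.** *For every smooth hypersurface of degree $d\ge n+3$ in $\mathbb P^n$, the entire curves in its complement cover a set of Hausdorff dimension at most $2n-2$.*

**Theorem 1.5.** *In the space of hypersurfaces $X\subset\mathbb P^n$ of degree $d$, the following hold outside a subset of real Hausdorff codimension at least $2$.*

1. *If $n\ge3$ and $d\ge2n-1$, then $X$ is Kobayashi hyperbolic.*
2. *If $n\ge2$ and $d\ge2n+1$, then $\mathbb P^n\setminus X$ is Kobayashi hyperbolic and hyperbolically embedded in $\mathbb P^n$.*

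These results stop short of the conjectures in two respects. The exceptional sets are not shown to be algebraic, and Theorem 1.3 assumes tameness. Corollary 1.4 and Theorem 1.5 carry no growth hypothesis.

### 1.4. Overview of the Approach

Lemma 1.1 comes from two opposite estimates for the degree of the cotangent space to the jets of the curve. The upper bound uses an auxiliary jet differential. Its construction is modelled on Demailly's probabilistic estimates [De] and on Faltings–Wüstholz [FW]. The lower bound uses the slope method of Bost [Bo] and Bogomolov–McQuillan [BM], together with the theorem of Campana–Păun [CP]. Our language of lattices is a variant of that of adelic curves [CM].

For Lemma 1.2, auxiliary polynomials in the style of Bombieri–Pila [BP] replace each leaf by a thin semialgebraic set of complexity $N^{O(1)}$. As in Yomdin's quantitative Sard theory [YC], such a family typically moves with polynomial speed. This motion cannot coexist with the exponential decay of $\xi$. No analysis of the singularities of the foliation is needed.

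Theorem 1.5 then follows from the vector fields of Clemens [Cl] and Voisin [Vo]. The idea of applying their argument to entire curves through Hausdorff dimension is due to [GHX]. There, exponential complexity costs a number of directions in the space of equations. Here the complexity is subexponential and no direction is lost, so small dimensions require no separate treatment.

### 1.5. Structure of the Paper

Section 2 sets up degrees and slopes along an entire curve. Sections 3 and 4 prove the two key lemmas, independently of each other. Section 5 deduces the main results, and Section 6 lists open questions.

## 2. Preliminaries

### 2.1. Nevanlinna Theory

We use the notation of [Ha]. By Borel's lemma, outside a set of finite logarithmic measure,
$$T\big(r+r/T(r)\big)\le2T(r).\tag{2.1}$$
At such radii, the area of $f$ on $|t|<r$ is $O(T(r)^2)$.

**Lemma 2.1.** *Put $\mu(r)=2+\max_{|t|\le r}\|f'\|$. If $\log\log\mu(r)=o(T(r))$, or if $f$ omits a hypersurface, then $f$ is tame.*

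*Proof.* Let $r$ satisfy (2.1). In the first case, use $G_r(a,t)\le\log(2r/|t-a|)$ and split the integral at $|t-a|=1/\mu$. This gives $T^*=O(T^2\log(r\mu))$, and $\log r=O(T)$.

In the second case, let $s$ be an equation of the hypersurface with $\|s\|\le1$. Then $-\log\|s\circ f\|$ is a nonnegative potential of a multiple of $f^*\omega_{\rm FS}$. Its maximum on $|t|=r$ bounds $T^*$, and is $O(T^2)$ by Poisson's inequality and (2.1). ∎

### 2.2. Models and Degrees

Until the end of Section 3, let $k,f,X,K$ be as in Lemma 1.1, and write $D=d/dt$. Since $X$ is not uniruled, $f$ is not rational, so $\log r=o(T(r))$.

Fix radii $r_\nu\to\infty$ satisfying (2.1), and put $T_\nu=T(r_\nu)$. If $f$ is tame, choose them so that also $\log T^*(r_\nu)=o(T_\nu)$. The lemma on the logarithmic derivative states that
$$m(r,h'/h)=O\big(\log^+T(R,h)+\log R+\log^+\tfrac1{R-r}\big)\qquad(2\le r<R).$$
By induction on the order of differentiation, every $h\in K^*$ satisfies
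$$T\big(r_\nu+\theta r_\nu/T_\nu,\,h\big)=O(T_\nu)\quad(0\le\theta<1),\qquad m(r_\nu,h'/h)=o(T_\nu).\tag{2.2}$$

A *model* is a smooth projective $k$-variety $Y$ with a morphism to $X$ and $k(X)\subset k(Y)\subset K$. Models form a countable directed system, and $f$ lifts to each of them as a map $f_Y$. After passing to a subsequence, every line bundle $\mathcal L$ on every model has a degree $\alpha(\mathcal L)$, defined by
$$\int G_{r_\nu}(a,\cdot)\,f_Y^*c_1(\mathcal L)=\big(\alpha(\mathcal L)+o(1)\big)T_\nu.\tag{2.3}$$
This holds locally uniformly in $a$, with $\alpha$ independent of $a$. Indeed, Harnack's inequality gives $G_r(a,t)=(1+O(|a|/R_0))G_r(0,t)$ for $|t|\ge R_0$, and the disc $|t|<R_0$ contributes $O(\log r)$.

The degree is numerical and compatible with pullback. By the First Main Theorem it is nonnegative on effective divisors defined over $k$, hence on all effective divisors. Thus $\alpha$ is a movable class on every model. An *open model* is the complement, in a model, of an effective divisor of degree zero.

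The next lemma is a form of McQuillan's tautological inequality.

**Lemma 2.2.** *Let $g:\mathbb C\to Y$ be given by a $K$-point of a smooth projective $k$-variety. Let $\Delta\subset Y$ be a simple normal crossing divisor over $k$, possibly empty, omitted by $g$. Then on some open model, $g'$ is a regular section of the pullback of $T_Y(-\log\Delta)$.*

*Proof.* The point $[g':1]$ defines a morphism from a model to the projective completion of $T_Y(-\log\Delta)$. The curve does not meet the divisor at infinity. Its proximity to that divisor is $o(T_\nu)$ by (2.2), because $\|g'\|\le C\sum|h_i'/h_i|$ for finitely many $h_i\in K^*$. So the pullback of that divisor has degree zero. ∎

Hence derivatives of local regular functions on an open model are regular on a higher open model. By iteration, each jet of $g$ defines a morphism from an open model to the corresponding jet space of $Y$.

### 2.3. Lattices and Slopes

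A *lattice* is a finite-dimensional $K$-vector space $V$, together with a vector bundle on an open model whose generic fibre, extended to $K$, is $V$. A bundle is identified with its pullbacks. The determinant extends to the whole model, uniquely up to divisors of degree zero. So $\deg V=\alpha(\det V)$ and the *slope* $\deg V/\dim V$ are well defined.

Any subspace becomes a subbundle on a sufficiently high model. Thus subspaces and quotients are lattices, and the degree is additive. A bundle on a projective $k$-variety with a given $K$-point defines a lattice, denoted by the same symbol. In particular, each model $Y$ gives a lattice $\Omega_Y$ and its dual $\Theta_Y=\operatorname{Der}_k(k(Y),K)$.

A vector or a linear map is *bounded* if it is regular on some open model. A bounded bijection does not decrease the degree. We write $V\ge c$ if all nonzero quotients of $V$ have slope at least $c$. We need four properties.

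**(L1)** If $V\ge c$ and $V\to V'$ is bounded and onto, then $V'\ge c$. An extension of two lattices that are $\ge c$ is $\ge c$. Both facts follow from the definitions.

**(L2)** There is a largest subspace $V^{\ge c}\subset V$ that is $\ge c$, and all nonzero subspaces of $V/V^{\ge c}$ have slope less than $c$. The first claim follows from (L1). For the second, a subspace of least dimension among those of slope at least $c$ would be $\ge c$, and so would its preimage.

**(L3)** If $V\ge c$, then a torsion-free extension $\mathcal V$ to a model has minimal slope $\mu_{\alpha,\min}(\mathcal V)\ge c$. Indeed, the Harder–Narasimhan filtration is unique, hence defined over $k$. For a torsion-free quotient $\mathcal Q$ of rank $r$, the map $\bigwedge^r\mathcal V\to\det\mathcal Q$ induces a bounded map from the determinant of the quotient lattice to $\det\mathcal Q$.

**(L4)** If $V_1\ge c_1$ and $V_2\ge c_2$, then $V_1\otimes V_2\ge c_1+c_2$. To see this, pass to a model on which a given quotient is a quotient bundle. Apply (L3) and the additivity of $\mu_{\alpha,\min}$ under reflexive tensor products, valid for every movable class [GKP].

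**Theorem 2.3** (Campana–Păun [CP, Theorem 1.1]). *Suppose that a foliation on a projective manifold has $\mu_{\alpha,\min}>0$ for some movable class $\alpha$. Then its leaves are algebraic, with rationally connected closures.*

### 2.4. Semialgebraic Sets

Consider subsets of a fixed $\mathbb R^p$ depending on a large integer $N$. Call such a set *simple* if it is a Boolean combination of $N^{O(1)}$ polynomial inequalities of degree $N^{O(1)}$, with arbitrary real coefficients. A map is simple if its graph is. Cylindrical decomposition [BPR, Chapters 5 and 11] gives the following facts, with exponents independent of the coefficients.

- A first-order formula of bounded length in simple sets defines a simple set.
- A simple map has a simple section over its image.
- The domain of a simple function of one variable splits into $N^{O(1)}$ intervals and points, on each of which the function is monotone.

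We also use an elementary estimate. Let $J\subset(0,1)$ be a union of $A$ intervals on each of which $\varphi$ is monotone, and let $|\varphi|\le M$. Then for all $\sigma\in J$ outside a set of measure $A(\delta+2/\lambda)$,
$$\sigma+\delta\in J\quad\text{and}\quad|\varphi(\sigma+\delta)-\varphi(\sigma)|\le\lambda M\delta.\tag{2.4}$$
This holds because the integral of the increment within each interval is at most $2M\delta$.

## 3. Proof of Key Foliation Lemma 1.1

### 3.1. Absence of Positive Directions

**Proposition 3.1.** *For every $c>0$ there is a model $Y$ such that $\Theta_Y^{\ge c}$ maps to zero in $\Theta_X$.*

The subspace $\Theta_Y^{\ge c}$ need not be defined over $k(Y)$, so Theorem 2.3 does not apply directly.

*Proof.* Suppose that the assertion fails. Let $A_Y\subset\Theta_Y$ be the intersection of the images of $\Theta_{Y'}^{\ge c}$ over all models $Y'\to Y$. These images decrease as $Y'$ grows, so $A_Y$ is one of them. Hence $A_Y\ge c$, the maps $A_{Y'}\to A_Y$ are onto, and $a=\dim A_X\ge1$.

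Let $\mathfrak a$ be the space of $k$-derivations of $K$ whose restriction to $k(Y)$ lies in $\Theta_Y^{\ge c}$ for every $Y$. It is the inverse limit of the $A_Y$ and maps onto each of them.

**Step 1. The space $\mathfrak a$ is closed under brackets.** Fix $Y$. Choose an open model $U\subset Y'$ on which $A_Y$ is a subbundle of the pullback of $T_Y$. A local section $\omega$ of its annihilator gives a regular form on $U$, and
$$\omega([\partial_1,\partial_2])=-d\omega(\partial_1,\partial_2)\qquad(\partial_1,\partial_2\in\mathfrak a).$$
So the bracket induces a bounded linear map $A_{Y'}\otimes A_{Y'}\to\Theta_Y/A_Y$. Its image is $\ge2c$ by (L4). The preimage in $\Theta_Y$ is then $\ge c$, and therefore lies in $\Theta_Y^{\ge c}$. As $Y$ is arbitrary, $[\partial_1,\partial_2]\in\mathfrak a$.

**Step 2. A formal leaf.** Choose $x_1,\dots,x_a\in k(X)$ and $\partial_1,\dots,\partial_a\in\mathfrak a$ with $\partial_ix_j=\delta_{ij}$. Let $\mathfrak a_0\subset\mathfrak a$ consist of the derivations killing all $x_j$. They kill $k(X)$. By Step 1, $\mathfrak a_0$ contains $[\partial_i,\partial_j]$ and $[\mathfrak a_0,\partial_i]$.

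The field of constants of $\mathfrak a_0$ is therefore stable under the $\partial_i$, which commute on it. Any product of $j$ elements of $\mathfrak a$ acts on this field as a $K$-linear combination of the $\partial^\beta$ with $|\beta|\le j$.

Let $H$ be very ample on $X$, with a rational trivialization, and give $V=H^0(X,mH)\otimes K$ the trivial lattice. For $s=\sum c_is_i$ and a differential operator $P$, write $P\cdot s=\sum c_iP(s_i)$. Put
$$V_j=\{s\in V:\partial^\beta\cdot s=0\text{ for }|\beta|<j\},\qquad V_\infty=\textstyle\bigcap_j V_j.$$
Then $\rho_j=\dim V_j/V_{j+1}\le\binom{j+a-1}{a-1}$.

For $s\in V_j$, the expression $\epsilon_j\cdots\epsilon_1\cdot s$ is a multilinear form in $\epsilon_1,\dots,\epsilon_j\in\mathfrak a$ with values in $H^m$. It depends only on their images in $A_X$, and it vanishes identically exactly when $s\in V_{j+1}$.

Choose models $X=Y_0\leftarrow Y_1\leftarrow\cdots$ such that $A_{Y_i}$ is a subbundle on an open model in $Y_{i+1}$. If $\epsilon_{i+1}$ restricts to a local section of this bundle, it sends local regular functions on $Y_i$ to local regular functions on that open model. So the multilinear form defines a bounded injection
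$$V_j/V_{j+1}\longrightarrow(A_{Y_0}\otimes\dots\otimes A_{Y_{j-1}})^*\otimes H^m.$$
Quotients of a trivial lattice have nonnegative degree. By (L4),
$$0\le\deg(V/V_\infty)\le\sum_j\rho_j\big(m\,\alpha(H)-cj\big).$$
With $J=2m\alpha(H)/c$, this gives $\sum_{j\ge J}\rho_j\le\sum_{j<J}\rho_j$. Hence $\dim V/V_\infty=O(m^a)$.

**Step 3. An algebraic fibration.** As $m$ varies, the $V_\infty$ form a homogeneous ideal. It defines a subscheme of $X_K$ of dimension at most $a$, containing the $K$-point $f$.

Differentiating the equations $\partial^\beta\cdot s=0$ shows that $V_\infty$ is stable when $\mathfrak a$ acts on the coefficients $c_i$. So its reduced echelon basis has entries killed by $\mathfrak a$. The subscheme is thus defined over a finitely generated field $K'\subset K$ killed by $\mathfrak a$, and $K''=K'\cdot k(X)$ has transcendence degree at most $a$ over $K'$. We may assume that $K'$ is algebraically closed in $K''$.

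By Abramovich–Karu [AK, Theorem 2.1], the extension $K''/K'$ is represented by a toroidal morphism $p:Y\to S$ of smooth projective varieties with simple normal crossing boundaries, where $Y$ is a model. Let $\Delta_S$ be the boundary of $S$ and $\Delta=p^{-1}(\Delta_S)_{\rm red}$. The map
$$T_Y(-\log\Delta)\longrightarrow p^*T_S(-\log\Delta_S)$$
is onto, so its kernel $\mathcal G$ is a subbundle. By counting dimensions, $\mathcal G$ and $A_Y$ are the same $K$-vector space.

**Step 4. Comparison of the two lattices.** Fix a positive integer $Q$. On the members of a finite affine cover of $Y$, let $z$ run through local equations of the components of $\Delta$, and let $b\in k(S)$ be a local equation of $\Delta_S$. Choose a birational model $Y'\to Y$ on which all $z^e/b^i$, for $1\le e\le Q$ and $0\le i\le Q$, are morphisms to $\mathbb P^1$.

Let $v$ be the valuation of a prime divisor on an open model where $A_{Y'}$ is a subbundle, and let $\partial$ be a section regular at $v$. On a member of the cover containing the centre of $v$, we have $0\le v(z)\le v(b)$. By Dirichlet's approximation theorem, some $h=z^e/b^i$ satisfies $|v(h)|\le v(b)/Q$. One of $h^{\pm1}$ is regular at the centre of $v$ on $Y'$, and $\partial b=0$. Therefore
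$$v(\partial z/z)=v(\partial h/h)\ge-v(b)/Q.$$

So the poles of the identity map $A_{Y'}\to\mathcal G$ are bounded by $p^*\Delta_S/Q$. It follows that $\mathcal G\ge c-\alpha(p^*\Delta_S)/Q$, and this number is positive for large $Q$.

By (L3), $\mathcal G$ has positive minimal slope, and so does its saturation in $T_Y$. By Theorem 2.3, the general fibres of $p$ are rationally connected. Their images in $X$ have positive dimension, since $A_X\ne0$, and cover a dense subset. Thus $X$ is uniruled, a contradiction. ∎

### 3.2. The Degree of the Jet Lattices

Let $M=\Omega_{K/k}$, with $D$ acting by $D(h\,dx)=h'\,dx+h\,dx'$. Fix $x_1,\dots,x_N\in K$, regarded as a $K$-point of $\mathbf P=(\mathbb P^1)^N$. Put $h=\alpha(\mathcal O(1,\dots,1))$, so that $\deg\Omega_{\mathbf P}=-2h$.

Let $J_j$ be the space of $j$-jets of $\mathbf P$. By Lemma 2.2, its cotangent bundle gives a lattice $E_j$, with basis the symbols $dx_a^{(i)}$, $i\le j$. We have $E_j/E_{j-1}\cong\Omega_{\mathbf P}$. The operator $D$ sends local sections of $E_j$ to local sections of $E_{j+1}$ on a higher open model. Put
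$$R_j=\ker(E_j\to M),\qquad\Lambda_j=E_j/R_j\subset M,$$
where $\Lambda_j$ carries the quotient lattice.

**Proposition 3.2.** $\limsup_{j\to\infty}\frac1j\deg\Lambda_j\le0$.

*Proof.* **Step 1. Coordinates adapted to the relations.** The space $R_j$ is the conormal space to the $k$-Zariski closure $Z_j\subset J_j$ of the jet. The subspaces $R_j/R_{j-1}\subset\Omega_{\mathbf P}$ increase with $j$. So they are constant, of some dimension $p$, for $j\ge e$.

Choose differential polynomials $y_1,\dots,y_p$ of order at most $e$, vanishing on the jet, whose differentials give a basis of $R_e/R_{e-1}$. Choose $y_{p+1},\dots,y_N$ among the variables $x_b^{(e)}$ so that $\vartheta=\det(\partial y_a/\partial x_b^{(e)})$ does not vanish on the jet.

Add the forms $dy_a^{(i)}$, for $a\le p$ and $i\ge1$, to $R_e$ one at a time, ordered first by $i$ and then by $a$. The resulting flag passes through every $R_{e+i}$. Call its rank one quotients $Q_{a,i}$.

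The operator $D$ induces bounded linear bijections $Q_{a,i}\to Q_{a,i+1}$. Each $Q_{a,i}$ maps boundedly onto a subquotient of $\Omega_{\mathbf P}$ independent of $i$. So $\deg Q_{a,i}$ increases to a finite limit $\sigma_a$. With $\sigma=\sum\sigma_a$,
$$\deg\Lambda_j=(-2h-\sigma+o(1))\,j.$$
It remains to prove $\sigma\ge-2h$.

Let $O=k[x_a^{(i)}:i\le e][1/\vartheta]$, where the $x_a^{(i)}$ are now indeterminates. Filter $O$ by the degree in these generators and $1/\vartheta$, so that $\dim O_{\le r}=O(r^{N(e+1)})$. Since
$$y_a^{(i)}=\sum_b\frac{\partial y_a}{\partial x_b^{(e)}}\,x_b^{(e+i)}+\text{terms of lower order},$$
the ring of differential polynomials of order at most $e+j$, with $\vartheta$ inverted, is the polynomial ring $O[y_a^{(i)}:a\le N,\ 1\le i\le j]$.

Give $x_a^{(i)}$ and $y_a^{(i)}$ weight $i$. In the $y$-coordinates, $D$ raises the weight by at most $1$ and the degree of the coefficients by at most a constant. Consider a polynomial in the $x_a^{(i)}$ whose weight, and whose degree in the undifferentiated $x_a$, are at most $Nm$. It is then a combination of $y$-monomials of weight at most $Nm$ with coefficients in $O_{\le Cm}$, where $C$ does not depend on $j$.

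**Step 2. An auxiliary jet differential.** Fix $0<\varepsilon<1$, take $j$ large, and then let $m\to\infty$. Write $l=e+j$ and $H_l=\sum_{i\le l}1/i$.

The bundle of $l$-jet differentials of weight at most $m$ on $\mathbb P^1$ has a filtration with one quotient $\mathcal O(-2r)$ for each monomial of degree $r$ in $x',\dots,x^{(l)}$. There are asymptotically $m^l/l!^2$ such monomials, and their mean degree is asymptotically $mH_l/(l+1)$. Twist by $\mathcal O(b)$, where
$$b=\lceil m(2H_l+1)/(l+1)\rceil\le m.$$
Apply Riemann–Roch and take the product over the $N$ factors. This gives a space $\mathcal S$ of sections of $\mathcal O(b,\dots,b)$ on $J_l$ with
$$\dim\mathcal S\ge(1-o(1))\Big(\frac{m^{l+1}}{l!\,(l+1)!}\Big)^N.\tag{3.1}$$
Its elements have weight at most $Nm$ and degree at most $b$ in each $x_a$, so Step 1 applies to them.

Put $i_0=\lfloor j^\varepsilon\rfloor$. For a monomial $\prod(y_a^{(i)})^{\mu_{a,i}}$, let $\mu_a=\sum_{i>i_0}\mu_{a,i}$. Call the monomial *typical* if
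$$|j\mu_a/m-(1-\varepsilon)\log j|\le2\qquad(a\le p).$$

Among monomials of weight at most $Nm$, the vector $(i\mu_{a,i}/Nm)$ becomes uniformly distributed in the standard simplex. The limit law is that of $(\chi_{a,i}/\Sigma)$, where $\Sigma$ is the sum of $Nj+1$ independent standard exponential variables, among them the $\chi_{a,i}$. We have $\mathbb E\,e^{s(\chi-1)}\le e^{s^2}$ for $|s|\le\frac12$. Taking $s=\pm\sqrt{i_0}/i$ gives
$$\mathbb P\Big(\Big|\sum_{i>i_0}\frac{\chi_{a,i}-1}{i}\Big|>1\Big)\le2e^{1-\sqrt{i_0}}.$$
Similarly $\mathbb P(|\Sigma-Nj|>j^{3/4})\le e^{-c\sqrt j}$ for some $c>0$. So the limiting proportion $\theta_j$ of atypical monomials decays faster than any power of $j$.

The vanishing of all atypical coefficients imposes at most
$$C'\,\theta_j\,m^{N(e+1)}\,\frac{(Nm)^{Nj}}{(Nj)!\;j!^N}$$
linear conditions, with $C'$ independent of $j$. By Stirling's formula, the ratio of this number to (3.1) is at most $\theta_j\,j^{O(1)}$, which is less than $1$ for large $j$. Hence there is a nonzero $P\in\mathcal S$ all of whose $y$-monomials are typical.

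**Step 3. The leading term.** Let $\mu$ be the multiplicity of $P$ along $Z_l$. Its leading term is a regular section of $S^\mu\Omega_{J_l}\otimes\mathcal O(b,\dots,b)$ over $Z_l$. It gives a nonzero bounded vector in $S^\mu R_l\otimes\mathcal O(b,\dots,b)$.

Generically, $Z_l$ is cut out by the equations of $Z_e$ and by the $y_a^{(i)}$ with $a\le p$. The remaining $y_a^{(i)}$ are algebraically independent over $k(Z_e)$. So the exponents of the $dy_a^{(i)}$ in the leading term come from monomials of $P$, and are typical.

Use the part of the flag above $R_{e+i_0}$ and take the lexicographically highest exponents. We obtain a nonzero bounded vector in
$$S^{\mu_0}R_{e+i_0}\otimes\bigotimes_{a\le p,\ i>i_0}Q_{a,i}^{\otimes\mu_{a,i}}\otimes\mathcal O(b,\dots,b)$$
for some $\mu_0\ge0$. It spans a line of nonnegative degree.

Lines in $S^{\mu_0}R_{e+i_0}$ have degree at most $0$, because $S^{\mu_0}E_{e+i_0}$ is filtered by line bundles of degree at most $0$. Hence
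$$0\le\sum_{a\le p}\mu_a\sigma_a+bh.$$
Multiply by $j/(m\log j)$ and let $j\to\infty$. This gives $(1-\varepsilon)\sigma+2h\ge0$. Finally let $\varepsilon\to0$. ∎

### 3.3. End of the Proof of Key Foliation Lemma 1.1

Let $n=\dim X$. Apply Proposition 3.1 with $c'=c/(2n)$, and let $W\subset\Omega_Y$ be the annihilator of $\Theta_Y^{\ge c'}$. Then $W$ contains $\Omega_X$, and $W\ge-c'$ by (L2).

Choose $x_1,\dots,x_N\in k(Y)$ such that, at each point of $Y$, the differentials of those regular there generate $\Omega_Y$. Then $\Omega_Y\to\Lambda_0$ is bounded. Put
$$B_j=\sum_{i\le j}K\,D^iB\ \subset\ W_j=\sum_{i\le j}K\,D^iW\ \subset\ \Lambda_j.$$
If a subspace $V\subset\Lambda_j$ is $\ge\gamma$, then so is $V+K\,DV\subset\Lambda_{j+1}$. This follows from (L1), because $D$ induces a bounded linear surjection $V\to(V+K\,DV)/V$. Hence $B_j\ge c$ and $W_j\ge-c'$.

There is $j_0$ such that $k(Y)$ lies in the field generated by derivatives of order at most $j_0$ of elements of $k(X)$. Then $\dim\Lambda_j\le n(j+j_0+1)$ and $\Lambda_{j-j_0}\subset W_j$. So $\Lambda_j/W_j$ is a quotient of $E_j/E_{j-j_0}$, and its degree is bounded below. Therefore
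$$\deg\Lambda_j\ge c\dim B_j-c'nj-O(1)=c\,(\dim B_j-j/2)-O(1).$$
If the spaces $B_j$ never stabilize, then $\dim B_j>j$, contradicting Proposition 3.2. So $B$ lies in a finite-dimensional $D$-stable subspace of $M$.

By Lemma 2.2, the contraction $\iota_D:B\to K$ is a bounded map to the trivial lattice. Since $B\ge c>0$, it vanishes.

Let $M_1$ be the set of $\omega\in M$ such that $\iota_D\omega=0$ and $K[D]\omega$ is finite-dimensional. It contains $B$. It is a submodule of the finitely generated module $M$ over the Noetherian ring $K[D]$, so it is finite-dimensional over $K$.

We check that $M_1$ is integrable; the analogous fact is familiar in control theory [AMP]. For $\omega\in M_1$, let $\beta_\omega$ be the class of $d\omega$ in $\bigwedge^2(M/M_1)$. It is $K$-linear in $\omega$, and
$$D\beta_\omega=\beta_{D\omega},\qquad\iota_D\beta_\omega=0,$$
the latter because $\iota_Dd\omega=D\omega$. The contractions of the $\beta_\omega$ with linear forms therefore span a finite-dimensional $D$-stable subspace of $M/M_1$ killed by $\iota_D$. By the definition of $M_1$, this subspace is zero. Thus $dM_1\subset M_1\wedge M$.

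On a model over which a basis of $M_1$ is defined, $M_1$ is the conormal space of a foliation $\mathcal F$. The lift of $f$ is tangent to $\mathcal F$ because $\iota_DM_1=0$. ∎

## 4. Proof of Key Rigidity Lemma 1.2

### 4.1. Semialgebraic Approximation of the Leaves

Fix a foliated chart. Constants depend only on the chart, and $N$ is large. Put
$$\eta=e^{-N^4},\qquad\delta=e^{-N^5},\qquad m=N^{13\ell},\qquad\tau=mN^6,\qquad j=mN^{12}.$$
We write $A\lesssim A'$, or $A=O^*(A')$, if $|A|\le\eta^{-C}A'$. Every fixed power of $1/\eta$ is negligible against $\delta^{-1/2}$. Let
$$Y_\eta=\{z\in Y^\circ:\eta\le|z_i|\le1/\eta\text{ for all }i\}.$$

Every regular function on $Y^\circ$ is $\lesssim1$ on $Y_{\eta/2}$. So the implicit function theorem and Cauchy's existence theorem give constants $C_1,C_2$ with the following properties, for each $z^0=(u^0,w^0,\dots)\in Y_\eta$.

- There are first integrals $\phi=(\phi_1,\dots,\phi_q)$ of $\mathcal F$, equal to $w$ on $u=u^0$. The map $(u,\phi)$ sends a neighbourhood of $z^0$ biholomorphically onto the polydisc of radius $\eta^{C_1}$ about $(u^0,w^0)$.
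- The *box* $\{z\in Y^\circ:|z-z^0|\le\eta^{C_2}\}$ lies in this neighbourhood and is mapped into the concentric polydisc of radius $\eta^{C_1+1}$.
- The first two derivatives of $\phi$ as a function of $(u,w)$, and of $z$ as a function of $(u,\phi)$, are $\lesssim1$.

Let $\partial_1,\dots,\partial_\ell$ be the commuting vector fields tangent to $\mathcal F$ with $\partial_iu_{i'}=\delta_{ii'}$. Let $\mathcal P$ be the space of polynomials in $(u,w)$ of degree less than $m$ in each variable, with the Euclidean norm on coefficients. For $x\in Y_\eta$, put
$$I_x=\{P\in\mathcal P:\partial^\beta P(x)=0\text{ for }|\beta|<j\}.$$
Let $W_x$ be the set of $z\in Y_\eta$ for which the linear map
$$I_x\ni P\longmapsto(\partial^\beta P(z))_{|\beta|\le\tau}$$
has Hilbert–Schmidt norm less than $e^{-\tau}$. Note that $x\in W_x$.

The set $\{(x,z):z\in W_x\}$ is simple. Indeed, let $A_x$ and $B_z$ be the matrices of the functionals $\partial^\beta P(x)$, $|\beta|<j$, and $\partial^\beta P(z)$, $|\beta|\le\tau$. As $\Gamma\to\infty$, the operator $(1+\Gamma A_x^*A_x)^{-1}$ decreases to the orthogonal projection onto $I_x$. So the condition reads
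$$\exists\,\Gamma>0:\quad\operatorname{tr}\big(B_z(1+\Gamma A_x^*A_x)^{-1}B_z^*\big)<e^{-2\tau}.$$
By Cramer's rule, this trace is a rational function of degree $N^{O(1)}$ in a bounded number of real variables.

Given an $(L,N)$-disc, let $Z$ be the set of zeros of $g_0\cdots g_E$ in $|t|\le1+1/(2N)$. By Jensen's formula, there are $O(N^2)$ of them, counted with multiplicity, and each has modulus at least $e^{-N}$. With $\rho=e^{-4N}$, put
$$U=\{|t|\le1,\ \operatorname{dist}(t,Z)\ge\rho\},\qquad U^+=\{|t|\le1+\tfrac1{4N},\ \operatorname{dist}(t,Z)\ge\rho/2\}.$$

**Lemma 4.1.** *If $x=g(0)$, then $g(U^+)\subset W_x$.*

*Proof.* In the Riesz decomposition of $-\log|g_i|$ on $|t|<1+1/N$, the zeros in $Z$ contribute $O(N^3)$ on $U^+$. The rest contributes $O(N^2)$ by Harnack's inequality. So $|g_i|\ge\eta$ on $U^+$, and $g(U^+)\subset Y_\eta$.

Let $P\in I_x$ have norm $1$, and let $|\beta|\le\tau$. The function $\partial^\beta P$ is given by a Laurent polynomial with exponents $O(\tau)$ and coefficient sum at most $(C\tau)^{C\tau}$. Hence $(g_0\cdots g_E)^{C\tau}(\partial^\beta P)\circ g$ is holomorphic and bounded by $(C\tau)^{C\tau}$ on $|t|\le1+1/N$.

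Since $g$ is tangent to $\mathcal F$, this function vanishes to order at least $j-\tau$ at $0$. By Schwarz's lemma, for $t\in U^+$,
$$|\partial^\beta P(g(t))|\le(C\tau)^{C\tau}\eta^{-C\tau}e^{-(j-\tau)/(2N)}\le e^{-2\tau}.$$
The matrix in question has $N^{O(1)}$ entries, so $g(t)\in W_x$. ∎

**Lemma 4.2.** *For any $x$, any box and any $a\le q$, the values of $\phi_a$ on the part of $W_x$ in the box do not include $m$ points at mutual distances at least $\delta^2$. In particular, they are covered by fewer than $m$ discs of radius $\delta^2$.*

*Proof.* Suppose that $z^1,\dots,z^m\in W_x$ give such values. Since $m^{\ell+1}>j^\ell$, there is $P\in I_x$ of norm $1$ depending only on $(u,w_a)$.

Expand $P$ in its Taylor series along the local leaf at $z^i$. The derivatives of order at most $\tau$ are smaller than $e^{-\tau}$. Over the polydisc $|u-u^0|\le\delta^3$, Cauchy's estimates bound the remainder by $\eta^{-Cm}(C\eta)^\tau$. So $|P|\le3e^{-\tau}$ on that part of the leaf.

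On these $m$ leaves, the values of $w_a$ over any point of the polydisc are at mutual distances at least $\delta^2/2$. Apply Lagrange interpolation in $w_a$, and then Cauchy's estimates in $u$. We obtain
$$1=\|P\|\le e^{-\tau}\delta^{-Cm}=e^{-mN^6+CmN^5},$$
which is false for large $N$. ∎

### 4.2. Moving the Approximate Leaves

Let $\Lambda\ge1$ be a parameter, later chosen to be a fixed power of $N$. Say that $z'\in W_{x'}$ *follows* $z\in W_x$ if
$$|z'-z|_z\le\Lambda\delta\tag{4.1}$$
and, for all $v\in\mathbb C^E$ with $|v|\le\delta^{1/2}$,
$$\big|\operatorname{dist}(z+v,W_x)-\operatorname{dist}(z'+v,W_{x'})\big|\le\Lambda\delta^{3/2}.\tag{4.2}$$
Call $x'$ a *neighbour* of $x$ if $x'\in W_{x'}$ follows $x\in W_x$, and every point of $W_x$ is followed by some point of $W_{x'}$. This relation is simple, with exponents independent of $\Lambda$.

**Lemma 4.3.** *Let $x:(0,1)\to Y_\eta$ be simple. Then $x(\sigma+\delta)$ is a neighbour of $x(\sigma)$ for all $\sigma$ outside a set of measure $N^{O(1)}(\Lambda^{-1}+\delta)$. The exponent does not depend on $\Lambda$.*

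*Proof.* Call a set *small* if its measure satisfies such a bound. Let $z(\sigma)\in W_{x(\sigma)}$ be any simple choice, defined for $\sigma$ in a set $J$. We claim that $z(\sigma+\delta)$ is defined and follows $z(\sigma)$ outside a small subset of $J$.

For (4.1), apply (2.4) to the real and imaginary parts of $z_i/|z_i|$ and to $\log|z_i|$. The last function is piecewise monotone and bounded by $N^4$.

Let $J'$ be the set of $\sigma$ such that $\sigma,\sigma+\delta\in J$ and (4.2) fails. Choose a simple witness $v(\sigma)$ on $J'$, and put
$$\varphi(\sigma)=\operatorname{dist}\big(z(\sigma)+v(\sigma),W_{x(\sigma)}\big).$$
Both $v$ and $\varphi$ are simple and bounded by $\delta^{1/2}$. If $\sigma+\delta\in J'$, then the left side of (4.2), evaluated at $v(\sigma)$, is at most
$$|\varphi(\sigma+\delta)-\varphi(\sigma)|+|v(\sigma+\delta)-v(\sigma)|.$$
By (2.4), outside a small subset of $J'$ we have $\sigma+\delta\in J'$ and this sum is at most $\Lambda\delta^{3/2}$. That contradicts the choice of $v(\sigma)$. So $J'$ is small, and the claim follows.

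Apply the claim first to $z(\sigma)=x(\sigma)$. Then apply it to a simple choice of a point of $W_{x(\sigma)}$ with no follower in $W_{x(\sigma+\delta)}$, on the set where such a point exists. That set must be small. ∎

Condition (4.2) determines a follower almost uniquely in the directions transverse to $\mathcal F$.

**Lemma 4.4.** *Let $z^1,z^2\in W_x$ lie within $\eta^{C_2}/2$ of the centre of a box, with $|z^1-z^2|\le\delta^2$. If $p^1,p^2\in W_{x'}$ follow them, then $|\phi(p^1)-\phi(p^2)|\lesssim\delta^{3/2}$.*

*Proof.* Put $v=p^2-p^1$, so that $|v|\lesssim\delta$. Let $d(\cdot)$ be the distance to $W_{x'}$. By (4.2), for $0\le i<m$,
$$d\big(p^1+(i+1)v\big)=d(p^2+iv)\le d(p^1+iv)+3\Lambda\delta^{3/2}.$$
So there are points $p_i\in W_{x'}$ with $p_i=p^1+iv+O^*(\delta^{3/2})$. Taylor's formula gives
$$\phi(p_i)=\phi(p^1)+i\big(\phi(p^2)-\phi(p^1)\big)+O^*(\delta^{3/2}).$$
By Lemma 4.2, for each $a$, two of the values $\phi_a(p_i)$ are within $\delta^2$ of each other. This proves the lemma. ∎

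### 4.3. Rigidity at the Centre of a Disc

**Proposition 4.5.** *Let $(g,\xi)$ be an $(L,N)$-disc and $x=g(0)$. Every neighbour $x'$ of $x$ satisfies*
$$|\xi_0(\pi x'-\pi x)|\le3\Lambda\delta e^{-L}.\tag{4.3}$$

*Proof.* By Lemma 4.1, for each $t\in U^+$ we can choose $p(t)\in W_{x'}$ following $g(t)$, with $p(0)=x'$. No regularity of this choice is assumed. Write $\xi(t)$ in the basis $du,dw$, and set
$$\psi(t)=\xi(t)\big(p(t)-g(t)\big)\qquad(t\in U).$$
The vector $p(t)-g(t)$ is within $O^*(\delta^2)$ of the tangent space at $g(t)$. Hence
$$|\psi(t)|\le\Lambda\delta\,\|\xi(t)\|+O^*(\delta^2),\qquad\psi(0)=\xi_0(\pi x'-\pi x)+O^*(\delta^2).\tag{4.4}$$

We show that $\psi$ is almost holomorphic. Since $|g'|\lesssim1$ on $U^+$, there is $C_3$ such that the disc of radius $\eta^{C_3}$ about any $t_0\in U$ lies in $U^+$ and is mapped into the inner half of the box at $g(t_0)$.

On this disc, Lemma 4.4 shows that $\phi_a(p(t))$ changes by $O^*(\delta^{3/2})$ between points at distance at most $\delta^3$. By Lemma 4.2, its values lie in fewer than $m$ discs of radius $\delta^2$. Its total oscillation is therefore $O^*(m\delta^{3/2})=O^*(\delta^{3/2})$.

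Since $\xi$ annihilates $\mathcal F$, we can write $\xi=\sum_a\kappa_a(t)\,d\phi_a$ with $\kappa_a$ holomorphic and $|\kappa_a|\lesssim1$. On the part of the disc in $U$, we get
$$\psi(t)=\sum_a\kappa_a(t)\big(\phi_a(p(t_0))-\phi_a(g(t))\big)+O^*(\delta^{3/2}).$$
The sum is holomorphic in $t$. Glue these sums by a partition of unity with bounded overlap and gradients $\lesssim1$. We obtain a function $\Psi$ on $U$ with
$$|\Psi-\psi|+|\bar\partial\Psi|\lesssim\delta^{3/2}.$$

Apply the Cauchy–Pompeiu formula to $\Psi$ at $0$. The part of $\partial U$ off the unit circle has length $O(N^2\rho)$, and $1/|t|\le2e^N$ on it. By (D2) and (4.4),
$$|\psi(0)|\le\Lambda\delta\big(e^{-L}+O(N^2e^{-2N})\big)+O^*(\delta^{3/2}).$$
Since $L\le N$, this gives (4.3). ∎

### 4.4. End of the Proof of Key Rigidity Lemma 1.2

Put $\epsilon=e^{-L}$. For $i\le s$, let $S_i$ be the set of $x\in Y_\eta$ admitting a covector $\xi_0$ with two properties:

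- its $i$-th coefficient has modulus $1$, and the others have modulus at most $1$;
- (4.3) holds for every neighbour $x'$ of $x$.

These sets are simple, with exponents independent of $\Lambda$. By Proposition 4.5, their union contains the centres of all $(L,N)$-discs. We treat $S_1$, the other cases being the same.

Let $\Sigma\subset\mathbb C^s$ be the $\epsilon$-neighbourhood of $\pi(S_1)$. Intersect it with a complex line on which only $\zeta_1$ varies. The values of $\operatorname{Re}\zeta_1$ on this slice form $N^{O(1)}$ intervals. Suppose that they contain an interval of length $\lambda$.

Choose simple maps $\zeta(\sigma)$ into the slice and $x(\sigma)\in S_1$, for $0<\sigma<1$, such that
$$\operatorname{Re}\zeta_1(\sigma)=\text{const}+\lambda\sigma,\qquad |e(\sigma)|<\epsilon,\quad\text{where }e(\sigma)=\pi x(\sigma)-\zeta(\sigma).$$
Now fix $\Lambda$ to be a sufficiently large power of $N$. By Lemma 4.3 and (2.4), there is $\sigma$ such that $x(\sigma+\delta)$ is a neighbour of $x(\sigma)$ and $|e(\sigma+\delta)-e(\sigma)|\le\Lambda\epsilon\delta$. With the covector attached to $x(\sigma)$,
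$$\lambda\delta\le\big|\xi_0\big(\zeta(\sigma+\delta)-\zeta(\sigma)\big)\big|\le C\Lambda\epsilon\delta.$$
So $\lambda\le C\Lambda\epsilon$. The same argument applies to $\operatorname{Im}\zeta_1$. Each slice therefore has area at most $N^C\epsilon^2$.

By Fubini's theorem, the part of $\Sigma$ in a fixed ball has volume $O(N^C\epsilon^2)$. Hence the points $\pi(g(0))$ in a fixed ball are covered by $O(N^Ce^{(2s-2)L})$ balls of radius $e^{-L}$.

An $(L,N)$-disc remains one when $N$ is increased. Given $\theta>0$, we may thus take $N=\lceil e^{\theta L}\rceil$. Each point of $\mathcal R$ inside the ball lies in the doubled covering for infinitely many integers $L$. The series
$$\sum_Le^{(C\theta+2s-2-\beta)L}$$
converges for $\beta>2s-2+C\theta$. Letting $\theta\to0$ gives $\dim_H\mathcal R\le2s-2$. ∎

## 5. Proof of the Main Results

### 5.1. From Tame Curves to Discs

Any variety with a foliation of positive rank has an open subset that is a foliated chart. Moreover, finitely many prescribed nonzero rational functions can be included among its coordinates. To see this, take a small affine open set and invert a set of generators of its coordinate ring. Over a countable field there are only countably many foliated charts.

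Let $f$ be tame, in the setting of Section 2.2. Let $\mathcal E$ be an algebraic vector bundle over $k$, with a Hermitian metric, on a smooth subvariety of the ambient projective space containing $f(\mathbb C)$. A subspace $\mathcal B\subset\mathcal E\otimes K$ defines a subbundle of $f^*\mathcal E$.

A Hermitian holomorphic bundle on a closed disc has a holomorphic frame that is smooth up to the boundary and unitary there [Do]. Fix $a\in\mathbb C$ and put $a_\nu=a+e^{-T_\nu}$. Choose such a frame $\xi_1,\xi_2,\dots$ of $\mathcal B$ on $|t|\le r_\nu$. After a constant unitary change, the vectors $\xi_i(a_\nu)$ are orthogonal, with norms $e^{\lambda_1}\ge e^{\lambda_2}\ge\cdots$. Jensen's formula for the determinant and (2.3) give
$$\sum_i\lambda_i=(\deg\mathcal B+o(1))\,T_\nu.\tag{5.1}$$
The curvature of $\mathcal E$ is bounded, so $dd^c\log|\xi_i|\ge-Cf^*\omega_{\rm FS}$. Hence, throughout the disc,
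$$\log|\xi_i|\le C\,T^*(r_\nu).\tag{5.2}$$

**Lemma 5.1.** *Let $z=(z_1,\dots,z_E)\in(K^*)^E$ be a curve in a foliated chart, tangent to $\mathcal F$, with $\pi\circ z$ holomorphic at $a$. Assume the following.*

1. *Sections $\xi$ of $\mathcal B$ induce covectors on $Y^\circ$ along $z$ that annihilate $\mathcal F$ and satisfy $|\xi(y)|\le C|\xi|\,|y|_z$.*
2. *There is $c>0$ such that, for all large $\nu$, some $\xi=\sum c_i\xi_i$ with $\sum|c_i|^2=1$ induces at $a_\nu$ the pullback by $\pi$ of a covector of norm at least $e^{cT_\nu}$.*

*Then $\pi(z(a))\in\mathcal R(Y^\circ,\mathcal F,\pi)$.*

*Proof.* On $|t|\le r_\nu+r_\nu/(2T_\nu)$, write $z_i=g_i/g_0$, where the $g_i$ have no common zero and $\sum|g_i|^2=1$ on the boundary. Then $|g_i|\le1$. By (2.2) and Jensen's formula, the norm of $(g_i(a_\nu))_i$ is $e^{-O(T_\nu)}$. Also $\log|z_i(a_\nu)|=O(T_\nu)$, since each $z_i$ has finite order at $a$. So $|g_i(a_\nu)|\ge e^{-O(T_\nu)}$.

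Compose with a Möbius map of the unit disc onto $|t|<r_\nu$ sending $0$ to $a_\nu$, and normalize $\xi$. By (5.2), we obtain an $(L,N)$-disc with
$$L=\lfloor\min(c,1)\,T_\nu/2\rfloor,\qquad N=\lceil C'\,T^*(r_\nu)\rceil,$$
for a large constant $C'$. Tameness gives $\log N=o(L)$. Finally $|\pi z(a_\nu)-\pi z(a)|=O(e^{-T_\nu})$. ∎

### 5.2. Proof of Theorem 1.3 and Corollary 1.4

Let $X$ be defined over a countable algebraically closed field $k$. The union of its proper $k$-subvarieties has Hausdorff dimension at most $2n-2$. Let $x=f(a)$ lie outside this union, with $f$ tame.

The manifold $X$ is not uniruled, so Section 2.2 applies. Since $K_X$ is big, $c=\alpha(K_X)/n$ is positive. By (L2), $B=\Omega_X^{\ge c}$ is nonzero. Lemma 1.1 gives a foliation $\mathcal F$ annihilated by $B$.

Choose a foliated chart for $\mathcal F$ over $k$. Include among its coordinates a transcendence basis of $k(X)$, defining $\pi$, and enough elements of $k(X)$ to ensure $|y|_X\le C|y|_z$. The rational map $\pi:X\dashrightarrow\mathbb C^n$ is étale at $x$. By (5.1), $\lambda_1\ge(c+o(1))T_\nu$. So Lemma 5.1 applies to $\xi_1$, and $\pi(x)\in\mathcal R(Y^\circ,\mathcal F,\pi)$.

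There are countably many charts, and preimages under étale maps do not increase Hausdorff dimension. Lemma 1.2 now proves Theorem 1.3.

For Corollary 1.4, let $F$ be an equation of the hypersurface. Entire curves in the complement lift to the cyclic cover
$$\widehat X_F=\{Z_{n+1}^d=F\}\subset\mathbb P^{n+1}.$$
This cover is smooth, with ample canonical bundle $\mathcal O(d-n-2)$. The lifts omit $Z_{n+1}=0$, so they are tame by Lemma 2.1. Apply Theorem 1.3 and project to $\mathbb P^n$. ∎

### 5.3. Proof of Theorem 1.5

Let $\mathbb V$ be the space of forms of degree $d$, and $\mathcal X\subset\mathbb P^n\times\mathbb V$ the universal hypersurface. After discarding countably many hypersurfaces of $\mathbb V$, we consider only forms $F$ whose coefficients are algebraically independent over $\overline{\mathbb Q}$. Such forms are conjugate under $\operatorname{Aut}\mathbb C$, so the algebraic results on very general hypersurfaces quoted below apply to each of them. Let $k$ be the algebraic closure of the field generated by the coefficients of $F$.

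We treat two cases together.

- *Compact case.* Here $d\ge2n-1$, $f$ is a Brody curve in $X_F$, and $\mathcal E=\Omega_{\mathcal X}|_{X_F}$.
- *Logarithmic case.* Here $d\ge2n+1$, $f$ is an entire curve in $\mathbb P^n\setminus X_F$, and $\mathcal E=\Omega_{\mathbb P^n\times\mathbb V}(\log\mathcal X)|_{\mathbb P^n\times\{F\}}$. We apply Sections 2.2 and 5.1 to a lift of $f$ to $\widehat X_F$.

In both cases the curve is tame. The bundle $\mathcal E$ contains the trivial bundle $\mathbb V^*$, with quotient $\Omega_{X_F}$ or $\Omega_{\mathbb P^n}(\log X_F)$ respectively. Also $\alpha(\mathcal O(1))=1$.

**Step 1. The closure of the curve is not uniruled.** In the compact case, $X_F$ contains no rational curve, by Clemens [Cl].

In the logarithmic case, let $\Gamma\to\mathbb P^n$ be a map of degree $e>0$ from a smooth curve of genus $g$, with image not in $X_F$. Let $i$ be the number of points of $\Gamma$ over $X_F$. By Pacienza–Rousseau [PR, Corollary 4] and the Riemann–Hurwitz formula,
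$$2g-2+i\ge(d-2n)e.$$
If the map lifts to $\widehat X_F$, then $i\le e$, and therefore $g\ge1$. So every rational curve in $\widehat X_F$ lies in $Z_{n+1}=0$.

**Step 2. An upper bound for sections.** We claim that there is $\gamma$, with $\gamma<1$ in the compact case and $\gamma=1$ in the logarithmic case, having the following property. Every holomorphic section $\xi$ of $f^*\mathcal E$ on $|t|\le r_\nu$ with $|\xi|\le1$ on the boundary satisfies
$$\log|\xi(a_\nu)|\le(\gamma+o(1))\,T_\nu.\tag{5.3}$$

At $x=f(a)$, the dual of $\mathcal E$ is spanned by two kinds of vectors. The first are the vector fields given by the action of $\mathfrak{gl}_{n+1}$ on $\mathbb P^n\times\mathbb V$. They are global sections of $\mathcal E^*$, so $\xi(a_\nu)$ is $O(1)$ on them by the maximum principle.

The second are the vectors $(0,G)$ with $G(x)=0$. These are spanned by the forms $(x_iZ_j-x_jZ_i)P$, where $P$ is a monomial of degree $d-1$. Choose a holomorphic lift $\tilde f$ to $\mathbb C^{n+1}\setminus0$ with $\|\tilde f(a_\nu)\|=1$. For a fixed $P$, put
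$$l_{ij}=\xi\big(0,(\tilde f_iZ_j-\tilde f_jZ_i)P\big).$$
These functions are holomorphic, and $\|l\|\le C\|\tilde f\|$ on the boundary. Pointwise, $l=\tilde f\wedge v$ for some vector $v$. So, unless it vanishes identically, $l$ defines a line through $f(t)$ depending holomorphically on $t$. Let $T_l$ be its characteristic in the Plücker embedding. Jensen's formula gives
$$\log\|l(a_\nu)\|\le T(r_\nu,a_\nu)-T_l(r_\nu,a_\nu)+O(1).$$
This proves (5.3) with $\gamma=1$.

In the compact case, $X_F$ contains no line. So the variety of pairs $(x,\text{line})$ with $x\in X_F$ on the line is finite over the Grassmannian, and the Plücker bundle is ample on it. Hence $T_l\ge\varepsilon_0T-O(1)$, with $\varepsilon_0>0$ and the error term independent of $l$. We may take $\gamma=1-\varepsilon_0$.

**Step 3. A subspace of large degree.** Let $c>0$ be small. Put $B=\Omega_{X_F}^{\ge c}$ in the compact case and $B=\Omega_{\widehat X_F}^{\ge c}$ in the logarithmic case. Let $b=\dim B$, and let $\mathcal B\subset\mathcal E\otimes K$ be the preimage of $B$. By Lemma 2.2, $B$ annihilates the derivative of the curve. We check that
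$$\deg\mathcal B>\gamma\,b.\tag{5.4}$$

In the compact case, $b\le n-2$. By (L2),
$$\deg\mathcal B=\deg B\ge d-n-1-cn\ge n-2-cn.$$
This exceeds $\gamma(n-2)$ for small $c$.

In the logarithmic case, $b\le n-1$. The map $\Omega_{\widehat X_F}\to\Omega_{\mathbb P^n}(\log X_F)$ is a bounded bijection. So
$$\deg\mathcal B\ge d-n-2-cn\ge n-1-cn,$$
which suffices if $b\le n-2$. If $b=n-1$, then $B$ is the kernel of contraction with $f'$. By the logarithmic form of Lemma 2.2, $\Omega_{\mathbb P^n}(\log X_F)/B$ has degree at most $0$. Hence $\deg\mathcal B\ge d-n-1\ge n>b$.

**Step 4. Conclusion.** Consider the frame of $\mathcal B$ from Section 5.1. By (5.1), (5.3) and (5.4), there is $c'>0$ such that $\lambda_{b+1}\ge c'T_\nu$ for large $\nu$. The subbundle $\mathbb V^*$ has codimension $b$ in $\mathcal B$. So some unit combination $\xi$ of $\xi_1,\dots,\xi_{b+1}$ satisfies
$$\xi(a_\nu)\in\mathbb V^*,\qquad|\xi(a_\nu)|\ge e^{c'T_\nu}.$$

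Apply Lemma 1.1 to the image of $B$ in the cotangent space of the resolved closure of the curve. The resulting variety and foliation are defined over a finite extension of $\overline{\mathbb Q}(F)$. They spread out to a variety over $\overline{\mathbb Q}$, mapping to $\mathcal X$ or to $\mathbb P^n\times\mathbb V$, with a foliation tangent to the fibres over $\mathbb V$. This foliation is annihilated by $\mathcal B$.

Choose a foliated chart for it over $\overline{\mathbb Q}$, with $\pi$ the map to $\mathbb V$. Include among its coordinates the ratios of $n+1$ independent linear forms, and of further linear forms in general position, none vanishing identically on the curve. In the logarithmic case, also include the quotients of the universal equation by the $d$-th powers of these forms. With enough such forms, the norm condition in Lemma 5.1 holds. Hence $F\in\mathcal R(Y^\circ,\mathcal F,\pi)$.

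There are countably many charts over $\overline{\mathbb Q}$. By Lemma 1.2, the forms admitting such a curve $f$ form a set of real Hausdorff codimension at least $2$ in $\mathbb V$. This set is a cone, so the same holds in $\mathbb P(\mathbb V)$.

Brody's theorem now gives part 1. For part 2, we use Green's theorem [Gr]: if neither $X_F$ nor its complement contains an entire curve, then the complement is hyperbolic and hyperbolically embedded. The condition on $X_F$ follows from part 1 when $n\ge3$, and from the genus formula when $n=2$. ∎

## 6. Further Perspectives

### 6.1. Removing Tameness

Tameness is used only to control (5.2). It can fail when the curve concentrates area in discs of doubly exponentially small radius. The sets $W_x$ of subexponential complexity do not see that area.

**Question 6.1.** Does Theorem 1.3 hold for all entire curves? Is the Kobayashi–Royden pseudometric of a manifold of general type nondegenerate almost everywhere?

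### 6.2. From "Almost Every" to "Generic"

Lemma 1.2 bounds the set of exceptional leaves but does not make them algebraic. That would require a version of McQuillan's theorem in arbitrary dimension and rank.

**Question 6.2.** In Lemma 1.1, if $f$ is Zariski dense over $\mathbb C$, must $B$ be zero?

A positive answer would show that no entire curve in a manifold of general type is Zariski dense.

## References

[AK] D. Abramovich, K. Karu, *Weak semistable reduction in characteristic 0*, Invent. Math. 139 (2000).

[AMP] E. Aranda-Bricaire, C. H. Moog, J.-B. Pomet, *A linear algebraic framework for dynamic feedback linearization*, IEEE Trans. Automat. Control 40 (1995).

[BK] G. Bérczi, F. Kirwan, *Non-reductive geometric invariant theory and hyperbolicity*, Invent. Math. 235 (2024).

[BM] F. Bogomolov, M. McQuillan, *Rational curves on foliated varieties*, in Foliation Theory in Algebraic Geometry, Springer, 2016.

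[Bo] J.-B. Bost, *Algebraic leaves of algebraic foliations over number fields*, Publ. Math. IHÉS 93 (2001).

[BP] E. Bombieri, J. Pila, *The number of integral points on arcs and ovals*, Duke Math. J. 59 (1989).

[BPR] S. Basu, R. Pollack, M.-F. Roy, *Algorithms in Real Algebraic Geometry*, 2nd ed., Springer, 2006.

[Br] R. Brody, *Compact manifolds and hyperbolicity*, Trans. Amer. Math. Soc. 235 (1978).

[Bro] D. Brotbek, *On the hyperbolicity of general hypersurfaces*, Publ. Math. IHÉS 126 (2017).

[Ca] B. Cadorel, *Generalized algebraic Morse inequalities and Hasse–Schmidt jet differentials*, arXiv:2604.19207.

[CHLX] T. Cui, L. Hou, J. Liu, S.-Y. Xie, *A symmetry method for key vanishing lemmas and the 2-jet Riemann–Roch thresholds*, arXiv:2606.19155.

[Cl] H. Clemens, *Curves on generic hypersurfaces*, Ann. Sci. École Norm. Sup. 19 (1986).

[CM] H. Chen, A. Moriwaki, *Arakelov Geometry over Adelic Curves*, Lecture Notes in Math. 2258, Springer, 2020.

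[CP] F. Campana, M. Păun, *Foliations with positive slopes and birational stability of orbifold cotangent bundles*, Publ. Math. IHÉS 129 (2019).

[De] J.-P. Demailly, *Holomorphic Morse inequalities and the Green–Griffiths–Lang conjecture*, Pure Appl. Math. Q. 7 (2011).

[Do] S. K. Donaldson, *Boundary value problems for Yang–Mills fields*, J. Geom. Phys. 8 (1992).

[FW] G. Faltings, G. Wüstholz, *Diophantine approximations on projective spaces*, Invent. Math. 116 (1994).

[GHX] B. Guo, L. Hou, S.-Y. Xie, *Kobayashi hyperbolicity conjecture*, arXiv:2612.13488.

[GKP] D. Greb, S. Kebekus, T. Peternell, *Movable curves and semistable sheaves*, Int. Math. Res. Not. (2016).

[Gr] M. Green, *The hyperbolicity of the complement of $2n+1$ hyperplanes in general position in $\mathbb P_n$, and related results*, Proc. Amer. Math. Soc. 66 (1977).

[Ha] W. K. Hayman, *Meromorphic Functions*, Clarendon Press, 1964.

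[HHMX] L. Hou, D. T. Huynh, J. Merker, S.-Y. Xie, *Vanishing of invariant 2-jet differentials and improved hyperbolicity degree bounds in dimension two*, arXiv:2603.14881.

[Mc] M. McQuillan, *Diophantine approximations and foliations*, Publ. Math. IHÉS 87 (1998).

[PR] G. Pacienza, E. Rousseau, *On the logarithmic Kobayashi conjecture*, J. Reine Angew. Math. 611 (2007).

[Si] Y.-T. Siu, *Hyperbolicity of generic high-degree hypersurfaces in complex projective space*, Invent. Math. 202 (2015).

[Vo] C. Voisin, *On a conjecture of Clemens on rational curves on hypersurfaces*, J. Differential Geom. 44 (1996).

[XZ] S.-Y. Xie, S. Zhao, *Kobayashi hyperbolicity of general surfaces via the Poincaré problem*, arXiv:2609.06644.

[YC] Y. Yomdin, G. Comte, *Tame Geometry with Application in Smooth Analysis*, Lecture Notes in Math. 1834, Springer, 2004.
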